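\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}

\def\ZZ{{\bf Z}}
\def\QQ{{\bf Q}}
\def\RR{{\bf R}}
\def\AA{{\bf A}}
\def\PP{{\bf P}}
\def\calO{{\mathcal O}}
\def\gtm{{\mathfrak m}}
\def\ol{\overline}
\def\Sha{{\rm III}}
\def\Frac{{\rm Frac}}
\def\RV{{\rm RV}}
\def\rv{{\rm rv}}
\def\ac{{\rm ac}}
\def\cha{{\rm char}}

\newtheorem{theorsect}{Theorem}[section]
\newtheorem{corsect}[theorsect]{Corollary}
\newtheorem{theor}{Theorem}[subsection]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{remsect}[theorsect]{Remark}

\begin{document}

\title{Local points and divisorial valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of an excellent integral scheme over $\QQ$. We prove that an $F$-variety which has
a point over the completion of $F$ at every divisorial valuation has a point over the henselization at every
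non-trivial valuation centered on the scheme. The same holds for schemes of dimension at most three whose residue
characteristics exceed a bound depending only on the size of the equations of the variety. For semi-global fields
of such residue characteristic, it follows that discrete valuations and patching define the same obstruction to
the Hasse principle. In particular, torsors under rational connected linear groups satisfy the Hasse principle
with respect to divisorial valuations. The proof treats one valuation at a time, using local uniformization and
quantifier elimination, and returns to models by compactness of the Riem--Zariski space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The motivation}
Let $T$ be a complete discrete valuation ring with residue field $k$, and let $F$ be a {\em semi-global field},
that is, the function field of a curve over $\Frac(T)$. There are two standard meanings of local solubility for an
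$F$-variety $Z$. The first is modeled on global fields: one asks for a point over the completion $F_w$ at every
discrete, or just every divisorial, valuation $w$. The second comes from the patching method of Harbater,
Hartmann and Krashen \cite{HHK1}, \cite{HHK2}: one fixes a regular projective $T$-model $X$ of $F$ and asks for a
point over $F_P=\Frac(\widehat\calO_{X,P})$ for every point $P$ of the closed fiber. Patching proves
local-global principles in the second sense, while the conjectures of the subject, such as those of
Colliot-Th\'el\`ene, Parimala and Suresh \cite{CPS}, are stated in the first.

Every $F_w$ contains some $F_P$ by \cite[7.4]{HHK2}, so solubility in the second sense implies solubility in the
first. The converse is the following problem. If $Z(F_w)\neq\emptyset$ for all divisorial $w$, is there a model
$X$ such that $Z(F_P)\neq\emptyset$ for all $P$? By a theorem of Harbater, Hartmann, Karemaker and Pop
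\cite{HHKP}, this amounts to asking whether local points at divisorial valuations force local points at all
valuations. For torsors under an algebraic group $G$, let $\Sha(F,G)$ and $\Sha_X(F,G)$ denote the sets of classes
in $H^1(F,G)$ which are trivial over all divisorial $F_w$ and over all $F_P$, respectively. The question is then
whether the inclusion
\begin{equation}\label{shaeq}
\bigcup_X\Sha_X(F,G)\subseteq\Sha(F,G)
\end{equation}
is an equality.

Positive answers are known for particular classes of varieties. They include quadrics (\cite{CPS}, see also
\cite{BGG}), torsors under groups that extend to reductive group schemes over a model and some further cases with
algebraically closed $k$ \cite[\S8]{HHK2}, and varieties with suitable smooth models (Mehmeti \cite{Meh}). Gille
and Parimala \cite{GP} treat twisted flag varieties in good residue characteristic, using Gille's theory of loop
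torsors \cite{Gil}. All these arguments use a group action or a good reduction hypothesis. To our knowledge, the
problem for general $Z$ was open even for $k={\bf C}$.

In this paper we solve the problem for arbitrary $Z$ when $\cha(k)$ is zero or is large in terms of $Z$. In
characteristic zero we also allow the surface $X$ to be replaced by any excellent scheme.

\subsection{The main results}
Let $S$ be a separated integral excellent noetherian scheme with function field $F$. A {\em model} is an
integral scheme $X$ with a proper birational morphism $X\to S$. An {\em $S$-valuation} is a non-trivial valuation
of $F$ with a center on $S$. It is {\em divisorial} if its ring is the local ring of a point of codimension one on
a normal model. We write $F_v^h$ for the henselization of $F$ at a valuation $v$. For a point $P$ of a normal
model $X$ we set $F_P^h=\Frac(\calO_{X,P}^h)$.

We say that an $F$-scheme $Z$ of finite type has {\em complexity at most $d$} if it is covered by open
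subschemes, each isomorphic to a closed subscheme of $\AA_F^d$ defined by polynomials of degree at most $d$. Every
$Z$ satisfies this for some $d$. We do not assume that $Z$ is smooth, proper or irreducible.

\begin{theorsect}\label{mainth}
For every $d$ there is an integer $N(d)$ with the following property. Let $S$ and $F$ be as above, and let $Z$ be
an $F$-scheme of finite type and of complexity at most $d$. Assume that either

(a) $S$ is a $\QQ$-scheme, or

(b) $\dim(S)\le3$ and every residue field of $S$ has characteristic zero or larger than $N(d)$.

Then the following conditions are equivalent:

(i) $Z(F_w)\neq\emptyset$ for every divisorial $S$-valuation $w$;

(ii) $Z(F_v^h)\neq\emptyset$ for every $S$-valuation $v$;

(iii) for every closed subset $S_0\subsetneq S$ there is a normal model $X$ such that $Z(F_P^h)\neq\emptyset$ for
all points $P\in X$ lying over $S_0$.
\end{theorsect}

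The bound $N(d)$ does not depend on $S$ or on the coefficients of the equations of $Z$. Case (a) covers function
fields of any dimension over a field of characteristic zero, and also fields such as
${\bf C}((x_1,\dots,x_n))$.

In the three corollaries below, $F$ is a semi-global field with residue field $k$. Divisorial valuations are
taken with respect to any projective $T$-model, so they include those given by closed points of the generic
fiber.

\begin{corsect}\label{semicor}
Let $Z$ be an $F$-scheme of finite type and of complexity at most $d$. Assume that $\cha(k)=0$ or $\cha(k)>N(d)$.
Then the following conditions are equivalent:

(i) $Z(F_w)\neq\emptyset$ for every divisorial valuation $w$;

(ii) $Z(F_w)\neq\emptyset$ for every discrete valuation $w$;

(iii) there is a regular projective $T$-model of $F$ such that $Z(F_P)\neq\emptyset$ for every point $P$ of its
closed fiber.
\end{corsect}

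\begin{corsect}\label{shacor}
If $\cha(k)=0$, then (\ref{shaeq}) is an equality for every algebraic group $G$ over $F$. If $\cha(k)>N(d)$, then
it is an equality for every smooth subgroup $G\subseteq{\rm SL}_{n,F}$ with $n^2\le d$ which is defined in the
space of matrices by equations of degree at most $d$.
\end{corsect}

\begin{corsect}[Hasse principle]\label{hassecor}
Let $G$ be a connected linear algebraic group which is rational as an $F$-variety. Let $G$ act on an $F$-variety
$Z$ of complexity at most $d$ so that $G(E)$ is transitive on $Z(E)$ for every field $E\supseteq F$. Assume that
$\cha(k)=0$ or $\cha(k)>N(d)$. If $Z(F_w)\neq\emptyset$ for every divisorial valuation $w$, then
$Z(F)\neq\emptyset$.
\end{corsect}

\begin{remsect}
(i) The problem remains open in small residue characteristic. Our method needs solubility of a system over a
henselian field to be governed by finitely many leading terms. In characteristic $p$, already the solubility of
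$x^p-x=a$ in $k((t))$ depends on the whole polar part of $a$.

(ii) The bound $N(d)$ comes from a compactness argument, and we give no estimate for it. So, for quadrics and
twisted flag varieties, we do not recover the explicit conditions on the residue characteristic in \cite{CPS} and
\cite{GP}.
\end{remsect}

\subsection{Overview}
The main implication of Theorem \ref{mainth} is (i)$\Rightarrow$(ii), and it reduces to valuations $v$ of rank
one. In \S\ref{henssec} we show that solubility of a system of equations passes from one henselian field to
another along any embedding of leading terms which matches the values of finitely many polynomials in the
coefficients. No map between the fields themselves is required. In \S\ref{monsec} we find a regular local ring
$R$ dominated by $v$, with parameters $u_1,\dots,u_m,y_1,\dots,y_n$, such that the $v(u_i)$ are rationally
independent and the values of these polynomials are units times monomials in the $u_i$.

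The proof, given in \S\ref{proofsec}, then splits into two cases. If $n>0$, the single divisor $y_1=0$ suffices.
A local point along it yields a point over the henselization of $\Frac(R/(y))$ at a monomial valuation, and the
leading terms of this field embed into those of $F_v^h$. If $n=0$, then $v$ is itself monomial. We show that
solubility is constant among the nearby monomial valuations with rationally independent weights, and we reach one
of them from a valuation with rational weights.

The tools in \S\ref{henssec} are standard. They are due to Pas \cite{Pas} and Basarab \cite{Bas} for valued
fields, and to Robinson--Zakon \cite{RZ} and Weispfenning \cite{Wei} for ordered groups. Replacing an arbitrary
place by a better one through Ax--Kochen--Ershov principles goes back to Kuhlmann and Prestel \cite{KP}. Denef
\cite{Den} and Loughran, Skorobogatov and Smeets \cite{LSS} use leading terms and toroidal models to deduce
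solubility over almost all $p$-adic fields from a condition at divisorial valuations. Our argument is in the same
spirit, with rational points in place of split fibers. The equivalence of (ii) and (iii) is proved in \cite{HHKP}
for semi-global fields, and we use the same compactness idea.

\section{Points over henselian fields}\label{henssec}
Valuations are written additively. The ring of a valuation $v$ and its maximal ideal are denoted by $\calO_v$ and
$\gtm_v$. For a valued field $L$ we write $k_L$ for the residue field, $\Gamma_L$ for the value group and
$\gtm_L$ for the maximal ideal.

\subsection{Leading terms}
The group of {\em leading terms} of $L$ is $\RV(L)=L^\times/(1+\gtm_L)$. It is an extension of $\Gamma_L$ by
$k_L^\times$, and it does not change under henselization. We denote the projection by $\rv$ and set $\rv(0)=0$.
An {\em embedding of leading terms} $\iota:\RV(L)\to\RV(L')$ is a homomorphism which restricts to a field embedding
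$k_L\to k_{L'}$ and induces an injective order preserving map $\Gamma_L\to\Gamma_{L'}$. We set $\iota(0)=0$.

An {\em angular component} is a homomorphism $\ac:L^\times\to k_L^\times$ which agrees with the residue map on
units. It is extended by $\ac(0)=0$. Every $\aleph_1$-saturated valued field has one, see \cite[\S5]{vdD}. Both
$\ac(x)$ and $v(x)$ are determined by $\rv(x)$.

Fix $d$, and let $M$ be the number of monomials of degree at most $d$ in $d$ variables. A tuple $a\in L^{M^2}$
lists the coefficients of $M$ polynomials of degree at most $d$, and so defines a closed subscheme
$Z_a\subseteq\AA_L^d$. Every closed subscheme defined by polynomials of degree at most $d$ has this form.

\begin{theor}[Pas]\label{pasth}
There are an integer $N_1$, polynomials $Q_1,\dots,Q_s$ over $\ZZ$ in $M^2$ variables, formulas
$\psi_1,\dots,\psi_r$ of the language of rings, and formulas $\theta_1,\dots,\theta_r$ of the language of ordered
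groups with $\infty$, such that the following holds. Let $(L,v)$ be a henselian valued field with an angular
component and with $\cha(k_L)$ zero or larger than $N_1$, and let $a\in L^{M^2}$. Then $Z_a(L)\neq\emptyset$ if
and only if, for some $i$,
$$k_L\models\psi_i(\ac\,Q_1(a),\dots,\ac\,Q_s(a))\quad{\rm and}\quad
\Gamma_L\cup\{\infty\}\models\theta_i(vQ_1(a),\dots,vQ_s(a)).$$
\end{theor}

In residue characteristic zero this is the elimination of field quantifiers \cite[4.1]{Pas}, applied to the
formula $Z_a(L)\neq\emptyset$. The equivalence is a single first order sentence, so by compactness it also holds
in large residue characteristic. We fix these data, and we add the coordinate functions to the list
$Q_1,\dots,Q_s$.

The next lemma is a form of Basarab's embedding theorem \cite{Bas}. We include the proof because we need it
without any purity assumption on the value groups.

\begin{lem}\label{liftlem}
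Let $L$ and $L'$ be henselian valued fields of residue characteristic zero, and assume that $L'$ is
$|L|^+$-saturated. Then every embedding of leading terms $\iota:\RV(L)\to\RV(L')$ is induced by an embedding of
valued fields $L\to L'$.
\end{lem}
\begin{proof}
Consider pairs $(E,j)$, where $E\subseteq L$ is a subfield and $j:E\to L'$ is an embedding with
$\rv\circ j=\iota\circ\rv$. The prime field gives such a pair. Choose a maximal one. Then $E$ is henselian,
because $j$ extends to the henselization, which has the same leading terms.

Suppose that $\xi\in k_L\setminus k_E$. If $\xi$ is transcendental over $k_E$, let $x\in L$ and $x'\in L'$ be any
lifts of $\xi$ and $\iota(\xi)$. Otherwise, let $g\in E[t]$ be a monic lift of the minimal polynomial of $\xi$,
and use Hensel's lemma to choose the lifts $x$ and $x'$ as roots of $g$ and $j(g)$. In both cases $x\mapsto x'$
extends $j$ to an embedding of the valued field $E(x)$. This extension induces $\iota$, because $\RV(E(x))$ is
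generated by $\RV(E)$ and $k_E(\xi)^\times$. Hence $k_E=k_L$.

Suppose that $\Gamma_E\neq\Gamma_L$. Choose $x\in L^\times$ whose value has infinite order or prime order $\ell$
modulo $\Gamma_E$, and choose $x'\in L'$ with $\rv(x')=\iota(\rv\,x)$. In the second case
$x^\ell\in E^\times(1+\gtm_L)$, since $k_E=k_L$. The groups $1+\gtm_L$ and $1+\gtm_{L'}$ are divisible, so we can
arrange that $x^\ell\in E$ and $x'^\ell=j(x^\ell)$ without changing the leading terms. In both cases $x\mapsto x'$
extends $j$ to the valued field $E(x)$, and $\RV(E(x))$ is generated by $\RV(E)$ and $\rv(x)$. Hence
$\Gamma_E=\Gamma_L$.

Thus $L/E$ is immediate. By \cite[Theorem 1]{Kap}, an element $x\in L\setminus E$ is a pseudo-limit of a
pseudo-Cauchy sequence in $E$ with no pseudo-limit in $E$. A henselian field of residue characteristic zero has
no proper immediate algebraic extension, so the sequence has transcendental type by \cite[Theorem 3]{Kap}. By
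saturation, its image has a pseudo-limit $x'\in L'$. By \cite[Theorem 2]{Kap}, $x\mapsto x'$ extends $j$ to the
valued field $E(x)$, which has the same leading terms as $E$. Hence $E=L$.
\end{proof}

\begin{prop}\label{transprop}
There is an integer $N(d)\ge N_1$ with the following property. Let $L$ and $L'$ be henselian valued fields of
residue characteristic zero or larger than $N(d)$, and let $\iota:\RV(L)\to\RV(L')$ be an embedding of leading
terms. Let $a\in L^{M^2}$ and $a'\in L'^{M^2}$ satisfy $\iota(\rv\,Q_j(a))=\rv\,Q_j(a')$ for $1\le j\le s$. If
$Z_a(L)\neq\emptyset$, then $Z_{a'}(L')\neq\emptyset$.
\end{prop}
\begin{proof}
Assume first that the residue characteristic is zero. We may replace $L'$ by an $|L|^+$-saturated elementary
extension. It has an angular component, and Lemma \ref{liftlem} gives an embedding $\phi:L\to L'$ inducing
$\iota$. Clearly $Z_{\phi(a)}(L')\neq\emptyset$. For every $j$, the elements $Q_j(\phi(a))$ and $Q_j(a')$ have the
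same leading term, hence the same value and angular component. So $Z_{a'}(L')\neq\emptyset$ by Theorem
\ref{pasth}.

If there were counterexamples $(L,L',\iota,a,a')$ of arbitrarily large residue characteristic, then a
non-principal ultraproduct of them would be a counterexample of residue characteristic zero.
\end{proof}

This is the integer $N(d)$ of Theorem \ref{mainth}.

\subsection{Varying the order on a lattice}
Call a vector $\lambda\in\RR^m$ {\em independent} if its coordinates are linearly independent over $\QQ$. Set
$\Gamma_\lambda=\{\lambda\cdot\alpha\,|\,\alpha\in\ZZ^m\}\subset\RR$.

\begin{lem}\label{orderlem}
Let $m\ge2$, let $\lambda\in\RR^m$ be independent, let $\theta$ be a formula of the language of ordered groups,
and let $\alpha_1,\dots,\alpha_s\in\ZZ^m$. Then the truth value of
$\theta(\mu\cdot\alpha_1,\dots,\mu\cdot\alpha_s)$ in $\Gamma_\mu$ is the same for all independent $\mu$ in a
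neighborhood of $\lambda$.
\end{lem}
\begin{proof}
For independent $\mu$, the group $\Gamma_\mu$ is dense in $\RR$, so it is regularly dense in the sense of
\cite{RZ}. Also, $[\Gamma_\mu:\ell\Gamma_\mu]=\ell^m$ for every prime $\ell$. The theory of regularly dense
ordered groups with these indices eliminates quantifiers after one adds the predicates of divisibility by positive
integers, see \cite{RZ} and \cite{Wei}. So our condition is equivalent to a fixed boolean combination of conditions
$\mu\cdot\beta>0$ and $\mu\cdot\beta\in e\Gamma_\mu$, for finitely many $\beta\in\ZZ^m$ and $e\ge1$. The second
condition means $\beta\in e\ZZ^m$ and does not depend on $\mu$. The first is constant near $\lambda$, because
$\lambda\cdot\beta\neq0$ unless $\beta=0$.
\end{proof}

\subsection{Spreading out a local point}
The following lemma is a standard consequence of Hensel's lemma.

\begin{lem}\label{spreadlem}
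Let $v$ be a valuation on a field $F$, and let $Z$ be an $F$-scheme of finite type with $Z(F_v^h)\neq\emptyset$.
Then there is a finite set $C\subset\gtm_v$ such that $Z(\Frac(R^h))\neq\emptyset$ for every normal local domain
$R$ with fraction field $F$ whose maximal ideal contains $C$. In particular, $Z(F_{v'}^h)\neq\emptyset$ for every
valuation $v'$ of $F$ which has $v$ as a coarsening.
\end{lem}
\begin{proof}
There is a finite extension $E/F$ inside $F_v^h$, of degree $e$ say, with $Z(E)\neq\emptyset$. Let
$v_1,\dots,v_l$ be the extensions of $v$ to $E$, where $v_1$ is induced from $F_v^h$. They correspond to the
maximal ideals of the integral closure of $\calO_v$ in $E$. By the Chinese remainder theorem, this integral
closure contains an element $\eta$ with residue $1$ at $v_1$ and residue $0$ at the other $v_i$.

We have $E\otimes_FF_v^h=\prod_iE_{v_i}^h$, and the first factor is $F_v^h$. So the characteristic polynomial $g$
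of $\eta$ over $F$ is congruent to $t^{e-1}(t-1)$ modulo $\gtm_v$. It is a power of the minimal polynomial and it
has a simple root, hence $E=F[t]/(g)$. Let $C$ be the set of coefficients of $g-t^{e-1}(t-1)$. If $C$ lies in the
maximal ideal of $R$, then $g$ has a root in $R^h$, so $E$ embeds into $\Frac(R^h)$ over $F$. The last assertion
follows because $\gtm_v\subseteq\gtm_{v'}$.
\end{proof}

\section{Uniformization of valuations of rank one}\label{monsec}

\subsection{Monomial valuations}\label{monvalsec}
Let $(R,\gtm)$ be a regular local ring with residue field $\kappa$ and regular system of parameters
$u_1,\dots,u_m$, where $m\ge1$. For $\lambda\in\RR_{>0}^m$, filter $R$ by the ideals
$(u^\alpha\,|\,\lambda\cdot\alpha\ge c)$, $c\in\RR$. The associated graded ring is a polynomial ring over $\kappa$
in the classes of the $u_i$. So the filtration defines a valuation $v_\lambda$ on $\Frac(R)$, the {\em monomial
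valuation} with weights $\lambda$.

For every $e$, an element $f\in R$ is congruent modulo $\gtm^e$ to a finite sum
$\sum_\alpha\varepsilon_\alpha u^\alpha$, with distinct exponents of total degree less than $e$ and with
$\varepsilon_\alpha\in R^\times$. If $f\neq0$, then $v_\lambda(f)=\min_\alpha\lambda\cdot\alpha$ for large $e$,
and one $e$ serves for all $\lambda$ in a given compact set. This gives the following three facts.

(M1) For $f\in\Frac(R)^\times$, the function $\lambda\mapsto v_\lambda(f)$ is continuous.

(M2) If $\lambda$ is independent, then $v_\lambda$ is the only real valuation which dominates $R$ and takes the
value $\lambda_i$ on each $u_i$.

(M3) If $\lambda$ is independent, then $v_\lambda$ has residue field $\kappa$ and value group $\Gamma_\lambda$.
Every leading term is uniquely of the form $c\cdot\rv(u^\alpha)$ with $c\in\kappa^\times$ and $\alpha\in\ZZ^m$.
Sending it to $c$ defines an angular component on the henselization.

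\begin{lem}\label{divlem}
If $R$ is the local ring of a point of a model $X$ and $\lambda\in\QQ_{>0}^m$, then $v_\lambda$ is a divisorial
$S$-valuation.
\end{lem}
\begin{proof}
Choose $c>0$ so that all $e_i=c/\lambda_i$ are integers. Extend the ideal $(u_1^{e_1},\dots,u_m^{e_m})$ to $X$,
blow it up and normalize. Let $R'$ be the local ring of the center of $v_\lambda$ on the resulting model. It
contains the $m-1$ elements $u_i^{e_i}/u_1^{e_1}$ with $i\ge2$, and their residues are algebraically independent
over $\kappa$. The dimension inequality gives $\dim(R')\le m-(m-1)=1$. So $R'$ is a discrete valuation ring
dominated by the ring of $v_\lambda$, and the two rings coincide.
\end{proof}

\subsection{Parameters with independent values}

\begin{prop}\label{unifprop}
Assume that $S$ is a $\QQ$-scheme or that $\dim(S)\le3$. Let $v$ be a real $S$-valuation, and let
$\Phi\subset F^\times$ be finite. Then there is a model on which the local ring $R$ of the center of $v$ is regular
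and has a regular system of parameters $u_1,\dots,u_m,y_1,\dots,y_n$, with $m\ge1$ and $n\ge0$, such that

(i) every element of $\Phi$ has the form $\varepsilon u^\alpha$ with $\varepsilon\in R^\times$ and
$\alpha\in\ZZ^m$;

(ii) the vector $(v(u_1),\dots,v(u_m))$ is independent.
\end{prop}
\begin{proof}
There is a regular model on which the divisors of the elements of $\Phi$ are supported on a strict normal crossings
divisor. For $\QQ$-schemes this is Hironaka's theorem in the form \cite{Tem1}. In dimension two it follows from
\cite{Lip}, and in dimension three from \cite{CP} and \cite{CJS}. So we can achieve (i) with $n=0$, and $m\ge1$
because $v$ is non-trivial. We obtain (ii) by the classical Perron procedure: we show that $m$ can be decreased,
keeping (i), whenever (ii) fails.

Let $\sum b_lv(u_l)=0$ with $0\neq b\in\ZZ^m$. Since all $v(u_l)$ are positive, $b$ has entries of both signs.
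Choose $i$ and $j$ with $b_i$ maximal and $b_j$ minimal. Blow up an ideal with stalk $(u_i,u_j)$, and replace $R$
by the local ring of the new center. This ring is regular, and the pullback of the divisor $u_1\cdots u_m=0$ has
strict normal crossings in it.

If $v(u_i)=v(u_j)$, then $u_i/u_j$ becomes a unit. The $u_l$ with $l\neq i$ are part of a regular system of
parameters and satisfy (i), so $m$ has decreased. If $v(u_i)>v(u_j)$, we replace $u_i$ by $u_i/u_j$, and in the
relation $b_j$ is replaced by $b_i+b_j$. The remaining case is symmetric. Since $b_j<b_i+b_j<b_i$, in the last two
cases either $\max(b)-\min(b)$ decreases, or it stays the same and fewer entries of $b$ are extremal. So the first
case occurs after finitely many steps.
\end{proof}

\section{Proof of the main results}\label{proofsec}

\subsection{Valuations of rank one}

\begin{prop}\label{rankoneprop}
In the situation of Theorem \ref{mainth}, condition (i) implies that $Z(F_v^h)\neq\emptyset$ for every real
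$S$-valuation $v$.
\end{prop}
\begin{proof}
Step 1. {\sl Preparation.} The ring of a divisorial valuation $w$ is an excellent discrete valuation ring. By
Greenberg's approximation theorem \cite{Gre}, a system of equations which is soluble in its completion is soluble
in its henselization. Hence $Z(F_w^h)\neq\emptyset$ for every divisorial $w$.

Cover $Z$ by open subschemes isomorphic to $Z_a$, where $a$ runs over a finite set $A\subset F^{M^2}$. Apply
Proposition \ref{unifprop} to the non-zero elements among the $Q_j(a)$, for $a\in A$ and $1\le j\le s$. We obtain
a ring $R$ with parameters $u_1,\dots,u_m,y_1,\dots,y_n$. For all $a$ and $j$ we have
\begin{equation}\label{moneq}
Q_j(a)=0\qquad{\rm or}\qquad Q_j(a)=\varepsilon_{a,j}u^{\alpha_{a,j}},\quad\varepsilon_{a,j}\in R^\times.
\end{equation}
Let $\kappa$ be the residue field of $R$, let $c_{a,j}\in\kappa^\times$ be the residue of $\varepsilon_{a,j}$, and
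set $\lambda=(v(u_1),\dots,v(u_m))$. We will apply Theorem \ref{pasth} and Proposition \ref{transprop} only to
valued fields whose residue field contains $\kappa$. This is allowed, since $\cha(\kappa)$ is zero or larger than
$N(d)$.

Step 2. {\sl The case $n>0$.} The ring $\ol R=R/(y_1,\dots,y_n)$ is regular, with parameters
$\ol u_1,\dots,\ol u_m$. Let $L_0$ be the henselization of $\Frac(\ol R)$ at the monomial valuation $v_\lambda$.
The coordinate functions are among the $Q_j$, so every $a\in A$ has coordinates in $R[(u_1\cdots u_m)^{-1}]$. It
therefore has an image $\ol a\in L_0^{M^2}$. Reducing (\ref{moneq}), we see that $Q_j(\ol a)=0$ if $Q_j(a)=0$, and
that $\rv\,Q_j(\ol a)=c_{a,j}\rv(\ol u^{\alpha_{a,j}})$ otherwise.

Let $\nu$ be the valuation of $F$ composed of the $y_1$-adic valuation of $F$, the $y_2$-adic valuation of
$\Frac(R/(y_1))$, and so on up to $y_n$, and finally the valuation $v_\lambda$ of $\Frac(\ol R)$. The $y_1$-adic
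valuation is a divisorial coarsening of $\nu$. So, by Step 1 and Lemma \ref{spreadlem}, there is an $a\in A$ with
$$Z_a(F_\nu^h)\neq\emptyset.$$

Set $L_1=L_0((t_n))\cdots((t_1))$. We give it the valuation composed of the $t_1$-adic, \dots, $t_n$-adic
valuations and that of $L_0$. This valuation is henselian, because its components are. The fields $F_\nu^h$ and
$L_1$ both have residue field $\kappa$. Their value groups are freely generated by the values of $y_i,u_l$ and of
$t_i,\ol u_l$, respectively, and both are the lexicographic product $\ZZ^n\times\Gamma_\lambda$. Hence
$$c\cdot\rv(u^\alpha y^\beta)\mapsto c\cdot\rv(\ol u^\alpha t^\beta),\qquad c\in\kappa^\times,$$
is an embedding of leading terms $\RV(F_\nu^h)\to\RV(L_1)$. It takes $\rv\,Q_j(a)$ to $\rv\,Q_j(\ol a)$ for every
$j$. By Proposition \ref{transprop}, $Z_{\ol a}(L_1)\neq\emptyset$.

A field $L$ with a non-trivial henselian valuation is large, so every $L$-scheme of finite type with an
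$L((t))$-point has an $L$-point, see \cite[\S1]{Pop}. The valuation of $L_0$ is non-trivial because $m\ge1$. Since
$Z_{\ol a}$ is defined over $L_0$, we can apply this $n$ times, and we get
$$Z_{\ol a}(L_0)\neq\emptyset.$$

Finally, $v$ dominates $R$ and $v(u_i)=\lambda_i$. So, by (M3), the map
$c\cdot\rv(\ol u^\alpha)\mapsto c\cdot\rv(u^\alpha)$ is an embedding of leading terms $\RV(L_0)\to\RV(F_v^h)$. It
takes $\rv\,Q_j(\ol a)$ to $\rv\,Q_j(a)$ for every $j$. A second application of Proposition \ref{transprop} gives
$Z_a(F_v^h)\neq\emptyset$.

Step 3. {\sl The case $n=0$.} Now $v=v_\lambda$ by (M2). If $m=1$, then $v$ is divisorial and we are done by
Step 1. Assume that $m\ge2$. For $\mu\in\RR_{>0}^m$, let $F_\mu^h$ be the henselization of $F$ at $v_\mu$.

For independent $\mu$, we give $F_\mu^h$ the angular component from (M3). The residue field is $\kappa$, and each
non-zero $Q_j(a)$ has angular component $c_{a,j}$ and value $\mu\cdot\alpha_{a,j}$. So the conditions $\psi_i$ of
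Theorem \ref{pasth} do not depend on $\mu$. The set of vanishing $Q_j(a)$ does not depend on $\mu$ either, hence
Lemma \ref{orderlem} applies to the conditions $\theta_i$. We obtain an open neighborhood
$\Omega\subset\RR_{>0}^m$ of $\lambda$ such that
\begin{equation}\label{consteq}
Z(F_\mu^h)\neq\emptyset\iff Z(F_\lambda^h)\neq\emptyset\qquad{\rm for\ all\ independent}\ \mu\in\Omega.
\end{equation}

Choose a rational vector $\rho\in\Omega$. By Lemma \ref{divlem} and Step 1, $Z(F_\rho^h)\neq\emptyset$. Let $C$ be
the finite set given by Lemma \ref{spreadlem} for $v_\rho$. By (M1), $v_\mu$ is positive on $C$ for all $\mu$ close
to $\rho$, and so $Z(F_\mu^h)\neq\emptyset$ for these $\mu$. Some of them are independent and lie in $\Omega$.
Hence $Z(F_\lambda^h)\neq\emptyset$ by (\ref{consteq}).
\end{proof}

\subsection{From valuations to models}

\begin{proof}[Proof of Theorem \ref{mainth}]
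The implication (ii)$\Rightarrow$(i) holds because $F_w^h\subseteq F_w$.

Assume (i), and let $v$ be an $S$-valuation. It dominates a noetherian local ring with fraction field $F$, so it
has finite rank by Abhyankar's inequality. Its coarsening of rank one is a real $S$-valuation. Hence
$Z(F_v^h)\neq\emptyset$ by Proposition \ref{rankoneprop} and Lemma \ref{spreadlem}. This proves (ii).

Assume (ii), and let $W$ be the part of the Riemann--Zariski space of $S$ lying over $S_0$. All valuations in $W$
are non-trivial. The space $W$ is compact in the constructible topology; this goes back to Zariski, see
\cite[\S3.2]{Tem2} for general schemes. For $v\in W$, let $C_v\subset\gtm_v$ be a finite set as in Lemma
\ref{spreadlem}. We may assume that $0\notin C_v$. The sets $\{v'\in W\,|\,C_v\subset\gtm_{v'}\}$ are constructible
and cover $W$. So finitely many of them cover $W$, say those given by $C_1,\dots,C_l$.

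Let $X$ be a normal model on which every element of $C_1\cup\dots\cup C_l$ defines a morphism to $\PP^1_S$; one
can take the normalized closure of the joint graph. Let $P\in X$ lie over $S_0$, and choose a valuation $v$ of $F$
dominating $\calO_{X,P}$. Then $C_i\subset\gtm_v$ for some $i$. For $c\in C_i$, either $c$ or $c^{-1}$ belongs to
$\calO_{X,P}$. Since $v(c)>0$, it follows that $c$ lies in the maximal ideal of $\calO_{X,P}$. Hence
$Z(F_P^h)\neq\emptyset$ by the choice of $C_i$. This proves (iii).

Assume (iii), and let $v$ be an $S$-valuation. Its center on $S$ is not the generic point, so we can take its
closure as $S_0$. Let $P$ be the center of $v$ on the resulting model $X$. The local homomorphism
$\calO_{X,P}\to\calO_v$ extends to the henselizations. The extension is injective, because $\calO_{X,P}^h$ is a
domain algebraic over $\calO_{X,P}$. So $F_P^h$ embeds into $F_v^h$ over $F$, and (ii) follows.
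\end{proof}

\subsection{Semi-global fields}

\begin{proof}[Proof of Corollary \ref{semicor}]
Clearly (ii) implies (i). By \cite[7.4]{HHK2}, the completion of $F$ at any discrete valuation contains $F_P$ for
some point $P$ of the closed fiber of a given model. So (iii) implies (ii).

Assume (i). Apply Theorem \ref{mainth} with $S$ a normal projective $T$-model of $F$ and $S_0$ its closed fiber.
The scheme $S$ is excellent of dimension two. We obtain a normal model $X$ with $Z(F_P^h)\neq\emptyset$ for all $P$
in the closed fiber. By Chow's lemma and \cite{Lip}, $X$ is dominated by a regular projective model $X'$. If
$P'\in X'$ lies over $P$, then $F_P^h$ embeds into $F_{P'}^h\subseteq F_{P'}$ over $F$. So $X'$ satisfies (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{shacor}]
We apply Corollary \ref{semicor} to a $G$-torsor $Z$. In characteristic zero there is nothing to check. In the
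second case we must bound the complexity of $Z$. By Hilbert's Theorem 90 the induced ${\rm GL}_n$-torsor is
trivial, so $Z$ embeds into ${\rm GL}_{n,F}$. Over a separable closure of $F$ it becomes a coset $gG$.
Multiplication by $g$ is a linear automorphism of the space of matrices. So $gG$ is closed in this space, and its
ideal is generated in degrees at most $d$. Both properties descend to $F$. Since $n^2\le d$, the complexity of $Z$
is at most $d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hassecor}]
By Corollary \ref{semicor}, there is a regular projective model with $Z(F_P)\neq\emptyset$ for every point $P$ of
the closed fiber. For a variety with an action of a rational connected linear group which is transitive in the
stated sense, this implies $Z(F)\neq\emptyset$ by the theorem of Harbater, Hartmann and Krashen
\cite[9.1]{HHK2}.
\end{proof}

\end{document}
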